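# Frequency-independent approximation of scattering by arbitrary smooth convex obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sound-soft scattering of a plane wave by a smooth convex body in $\mathbb R^d$, $d\ge2$, with no assumption on the curvature. We construct piecewise polynomial spaces, independent of the wavenumber $k$, that approximate the amplitude of the surface current at any prescribed algebraic rate, uniformly for $k\ge1$. We also give a fully discrete algorithm that evaluates the normalized amplitude at any point to tolerance $\tau$ in $O(\tau^{-\delta})$ operations, for any $\delta>0$ and however large $k$ is. Both results rest on new estimates that hold for rays grazing to any finite or infinite order.

## 1. Introduction

Let $K\subset\mathbb R^d$ be a compact convex body with $C^\infty$ boundary $\Gamma$, outward normal $\nu$ and exterior $\Omega$. For a unit vector $\alpha$, let $w$ be the outgoing solution of $(\Delta+k^2)w=0$ in $\Omega$ with $w=-e^{ik\alpha\cdot x}$ on $\Gamma$. The surface current $\eta$ and its amplitude $a$ are defined by
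$$\eta=\partial_\nu(e^{ik\alpha\cdot x}+w)=e^{ik\alpha\cdot x}a(x,k).$$
They determine the field:
$$w(x)=-\int_\Gamma\Phi_k(|x-y|)\,\eta(y)\,dS(y),\qquad \Phi_k(s)=\tfrac i4\Big(\frac k{2\pi s}\Big)^{d/2-1}H^{(1)}_{d/2-1}(ks).\tag{1}$$
The aim of hybrid numerical-asymptotic methods [3] is to compute $\eta$ to a prescribed accuracy at a cost independent of $k$.

### Previous results

For curves of positive curvature, Bruno, Geuzaine, Monro and Reitich [2] demonstrated such behaviour numerically. Domínguez, Graham and Smyshlyaev [5] analysed a method with about $k^{1/9}$ degrees of freedom. Ecevit and Özen [9] and Ecevit and Eruslu [8] reached $O(k^\varepsilon)$; see [1] for the sound-hard case. Ecevit [7] obtained a bounded number of degrees of freedom by building the leading term of the asymptotic expansion of $\eta$ into the integral equation.

These theorems are two-dimensional, and they count degrees of freedom rather than operations. Three-dimensional algorithms exist, for example [10], but I know of no frequency-uniform convergence proof for them.

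All these analyses rely on the expansion of Melrose and Taylor [13], which requires positive curvature. For higher-order grazing, Wang and Williams [18, 20] justify geometric optics up to $o(1)$ in the energy norm, under geometric hypotheses that can fail in three dimensions [19]. They list high-regularity approximations as an open problem [20]. Chandler-Wilde, Moiola, Spence and Smyshlyaev [4, Problem 1] ask for rigorous $k$-explicit derivative bounds on the amplitudes for general obstacles in two and three dimensions.

### Results

Throughout, $K$ is **any** smooth convex body. It may have flat points, line segments or flat faces. Constants may depend on $K$ and on fixed parameters such as $\varepsilon,\delta,j,n$. They never depend on $k,\alpha,x$, or on the quantities $r,\tau$ below. Put $\mu=\alpha\cdot\nu$.

**Theorem 1 (amplitude estimates).** For all $\varepsilon>0$, $j\ge0$ and $k\ge1$,
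$$\big|\partial_k^j\big(a-2ik\min(\mu,0)\big)\big|\le Ck^{2/3-j+\varepsilon},\qquad |\nabla_\Gamma^ja|\le Ck^{1+j/3+\varepsilon}\qquad\text{on }\Gamma .$$

Up to $\varepsilon$, these are the symbol estimates known for positive curvature.

To define the meshes, let $\rho$ be the signed distance to $\Gamma$ composed with a smooth convex nondecreasing function that is the identity on $[-r_0,\infty)$ and constant on $(-\infty,-2r_0]$, with $r_0>0$ small. Then $\rho$ is smooth, convex and 1-Lipschitz, and its derivatives of positive order are bounded. Moreover $K=\{\rho\le0\}$, and $\rho(x)\le-s<0$ implies $B(x,s)\subset K$.

Given $0<r<1/2$ and an integer $L$, let
$$\mathcal G=\big(\{0\}\cup\{\pm r^L(1+r)^i:i\ge0\}\big)\cap[-1/r,1/r].$$
Tile $\mathbb R^d$ by cubes of side $r$. On each cube, let $P_s$ be the Taylor polynomial of degree $L$ of $x\mapsto\rho(x+s\alpha)$ at the centre. Two points of $\Gamma$ in the same cube belong to the same *element* if $P_s-s'$ has the same sign ($-$, $0$ or $+$) at both, for all $s,s'\in\mathcal G$. Let $\mathcal V_r$ be the space of functions on $\Gamma$ that agree on each element with a polynomial of degree at most $q$.

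We have $\#\mathcal G\le Cr^{-2}$, and $m$ polynomials of bounded degree on $\mathbb R^d$ realize $O(m^d)$ sign vectors [14]. Hence
$$\dim\mathcal V_r\le C_{L,q}\,r^{-5d}.$$
The exponent does not depend on $L$ or $q$, and the space does not depend on $k$.

**Theorem 2 (uniform approximation).** For every $n$ there are $L,q,C$ such that
$$\sup_{k\ge1}\ \inf_{P\in\mathcal V_r}\ \sup_\Gamma|k^{-1}a(\cdot,k)-P|\le Cr^n .$$

**Corollary 3 (Galerkin method).** Let $d\in\{2,3\}$, and let $\eta_r(k)$ be the Galerkin solution of the star-combined integral equation [16] in $e^{ik\alpha\cdot x}\mathcal V_r$. For every $n$ there are $L,q,C$ such that, with $k'=\min(k,r^{-4n})$,
$$\big\|\eta-\tfrac k{k'}e^{i(k-k')\alpha\cdot x}\eta_r(k')\big\|_{L^2(\Gamma)}\le Cr^n\|\eta\|_{L^2(\Gamma)}\qquad\text{for all }k\ge1 .$$

In the next theorem, an *operation* is a real arithmetic operation, a comparison, or an evaluation of an elementary function, of $\rho$ or of $\nabla\rho$.

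**Theorem 4 (frequency-independent cost).** For every $\delta\in(0,1)$ there is an algorithm with the following property. Given $\tau\in(0,1/2)$, $k\ge\tau^{-\delta}$, $\alpha$ and $x\in\Gamma$, it computes $k^{-1}a(x,k)$ with error at most $C\tau$ in at most $C\tau^{-\delta}$ operations.

The omitted range $k<\tau^{-\delta}$ is that of conventional solvers, whose cost is polynomial in $k$. In these results errors are measured against $\|\eta\|\approx k$, so no relative accuracy is claimed in the deep shadow. The constants are not optimized.

The key step is that $a$ can be recovered from strongly damped problems, which are local and coercive.

**Theorem 5 (extrapolation).** There is $C_*$ such that for $0<\varepsilon\le1/4$, $n\ge2$, $j\ge0$ and $k\ge1$,
$$\Big|\partial_k^ja(x,k)-\sum_{l=1}^n(-1)^{l-1}\binom nl\partial_k^ja(x,k+ilk^{1-\varepsilon})\Big|\le Ck^{C_*-\varepsilon n/6}.$$

The proof uses no parametrix. It combines Agmon weights, a point-dependent version of the Fock–Leontovich parabolic scaling, and complex scaling along the normals. The last idea is due to Hargé and Lebeau [11] and Sjöstrand and Zworski [15] for strictly convex obstacles. The new point is that the dangerous commutators contain the shape operator as a factor. They therefore vanish where the damping supplied by curvature vanishes.

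**Conventions.** We may assume $k$ is large, since the estimates for bounded $k$ follow by compactness. Put $M=(\log k)^2$. We write $A\prec B$ if $|A|\le C_\beta k^\beta B$ for every $\beta>0$. A quantity is *negligible* if it is $O(k^{-n})$ for every $n$; an example is $k^Ce^{-cM}$.

## 2. Polynomial bounds

We use complex wavenumbers $\kappa=k+i\gamma$ and put $v=e^{-i\kappa\alpha\cdot x}w$. Then
$$(\Delta+2i\kappa\alpha\cdot\nabla)v=0\ \text{ in }\Omega,\qquad v=-1,\quad a=\partial_\nu v\ \text{ on }\Gamma .$$
Let $\Sigma$ be $\mathbb R^d$ or $\Gamma$, and let $S$ be real and Lipschitz on $\Sigma$. The quadratic form of $e^{-i\kappa S}(-\Delta_\Sigma-\kappa^2)e^{i\kappa S}$ is
$$b_S(f)=\int|\nabla f|^2+2\kappa\nabla S\cdot\operatorname{Im}(\bar f\nabla f)+\kappa^2(|\nabla S|^2-1)|f|^2 .$$
Consequently
$$-\operatorname{Im}\frac{b_S(f)}\kappa=\frac\gamma{|\kappa|^2}\int|\nabla f|^2+\gamma\int(1-|\nabla S|^2)|f|^2.\tag{2}$$

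**Lemma 6.** There is $C_0$ such that $v$ is holomorphic in $\kappa$ and $|\partial_x^\beta v|\le C_\beta k^{C_0+|\beta|}$ in each of two cases:

1. $|\gamma|\le2$ and $x$ lies in a fixed bounded subset of $\overline\Omega$;
2. $1/4\le\gamma\le k$, $x\in\overline\Omega$ and $|x|\le k$.

*Proof.* By elliptic estimates on balls of radius $1/k$, polynomial $L^2$ bounds suffice.

A smooth convex obstacle is nontrapping. Hence its cut-off Dirichlet resolvent is holomorphic and $O(1/k)$ on $L^2$ for $|\gamma|\le2$ and $k$ large ([12, 17]; see [6, §4.6]). This gives case 1.

In case 2, let $S$ be $\alpha\cdot x$ truncated to $[-3k,3k]$, and let $\chi_0\in C_c^\infty$ equal 1 near $K$. Apply (2) to $f=e^{-i\kappa S}(w+\chi_0e^{i\kappa\alpha\cdot x})\in H^1_0(\Omega)$. Its equation has a right side that is $O(k)$ and has fixed compact support. By Poincaré's inequality, $\|\nabla f\|\le Ck^2$. Integration along rays from $K$ then bounds $f$ polynomially in $L^2(|x|\le2k)$. ∎

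## 3. Local scales

Let $0<\gamma\le k$, and put $\sigma=1/\gamma$ and $\lambda=k/\gamma$. Thus $\kappa\sigma=\lambda+i$. Given $x_0\in\Gamma$ and a length $\ell\ge\sigma$, put
$$h=\sqrt{\sigma\ell},\qquad\theta=h/\ell=\sigma/h\le1.$$
Introduce coordinates $Y=(X,Z)$ by $x=x_0+\ell X\alpha+hZ$, with $Z\perp\alpha$. Define
$$R(Y)=\rho(x)/h,\qquad p(X)=R(X,0),\qquad\varphi=\tfrac12\big(X+\sqrt{1+|Z|^2}\big).$$

If $|\nabla_Y(\varphi'-\varphi)|\le1/8$, then $S'=\alpha\cdot x-\sigma\varphi'$ satisfies
$$1-|\nabla S'|^2=\theta^2\big(2\varphi'_X-\theta^2\varphi_X'^2-|\nabla_Z\varphi'|^2\big)\ge\theta^2/5 .$$
In particular $S'$ is 1-Lipschitz, that is,
$$\gamma\big(|x-y|-\alpha\cdot(x-y)\big)\ge\varphi'(y)-\varphi'(x).\tag{3}$$

Let $L_\Sigma=h^2e^{-i\kappa\alpha\cdot x}(-\Delta_\Sigma-\kappa^2)e^{i\kappa\alpha\cdot x}$, and let a subscript $\varphi$ indicate the weight $e^{-2\varphi}$. Apply (2) with $S=\alpha\cdot x-\sigma\varphi$ to $e^{i(\lambda+i)\varphi}f$, and use $|h\nabla\varphi|\le1$. For compactly supported $f\in H^1(\Sigma)$ this gives
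$$-\operatorname{Im}\Big(\frac{|\kappa|}\kappa\langle L_\Sigma f,f\rangle_\varphi\Big)\ge c\big(\lambda^{-1}\|h\nabla f\|_\varphi^2+\lambda\|f\|_\varphi^2\big).\tag{4}$$

From now on $1\le\gamma\le k/2$. Fix a large constant $\ell_K$.

- The point $x_0$ is *hidden* if $\rho(x_0-s\alpha)\le-M\sqrt{\sigma s}$ for some $s>0$.
- The pair $(x_0,\ell)$ is *admissible* if $\sigma\le\ell\le\ell_K$, $p(-1)\ge2$, and $|p|\le2M$ on $[-1,0]$.

**Lemma 7.** In $O(\log k)$ operations one can either certify that $x_0$ is hidden, or find an admissible $\ell$ with $3\le p(-1)\le4$ and $-M-1\le p\le4$ on $[-1,0]$.

*Proof.* As a function of $\ell$, the number $p(-1)=\rho(x_0-\ell\alpha)/\sqrt{\sigma\ell}$ is at most 1 at $\sigma$ and at least 4 at $\ell_K$. Its Lipschitz constant is polynomial in $k$, so bisection finds $\ell$ with $p(-1)\in[3,4]$. Now minimize the convex function $p$ on $[-1,0]$ to within 1 by ternary search. If a value at most $-M$ is found, $x_0$ is hidden. Otherwise the stated bounds hold. ∎

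**Lemma 8.** If $x_0$ is hidden, then $\partial_\kappa^ja(x_0,\kappa)$ is negligible for every $j$.

*Proof.* By Cauchy's estimate it suffices to treat $a(x_0,\kappa')$ for $|\kappa'-\kappa|\le1/2$. Use the scales belonging to $\kappa'$, with $\ell=s$. The disc $\{X=-1,\ |Z|<M/2\}$ then lies in the interior of $K$.

Let $\chi$ be a cutoff supported in $|Y|<M/4$ and equal to 1 for $|Y|\le M/8$. The function $f=1_{X>-1}\chi(1+v)$ is smooth on $\overline\Omega$ and vanishes on $\Gamma$. In $\Omega$, the function $L_{\mathbb R^d}f$ is polynomially bounded by Lemma 6 and is supported where $\varphi\ge M/16-1$. By (4), $\|f\|_\varphi$ is negligible. Elliptic estimates near $x_0$ finish the proof. ∎

**Lemma 9.** Let $(x_0,\ell)$ be admissible and let $A\ge2$ be fixed.

(a) Everywhere, $\varphi\ge|Y|/6-\max(R,0)/3-1$.

(b) On $\{|Y|\le AM,\ R\le AM\}$ we have $\partial_Y^\beta R\prec1$ for every $\beta$, and $|\nabla\rho(x)-\nu(x_0)|\prec h^{1/2}$.

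*Proof.* Note that $|R-p(X)|\le|Z|$. For $X\ge-1$, (a) is immediate. For $X\le-1$, convexity gives $p(X)\ge2|X|$. Hence $|Z|\ge2|X|-R$, and
$$2\varphi\ge|Z|-|X|=\tfrac13(|Z|+|X|)+\tfrac23(|Z|-2|X|)\ge\tfrac13|Y|-\tfrac23R .$$

For (b), the set $I=\{|X|\le AM,\ p\le2AM\}$ is an interval containing $[-1,0]$. Since $p(X)\ge-Xp(-1)$ for $X\ge0$, we have $|p|\le CM^2$ on $I$. Also $|p^{(n)}|\le C_n\ell^n/h\le C_nk$ for every $n\ge1$. The Landau–Kolmogorov inequality on unit subintervals of $I$ gives $|p^{(j)}|\le CM^2k^{j/n}$. As $n$ is arbitrary, $p^{(j)}\prec1$ on $I$. Moreover, all derivatives of
$$R-p=Z\cdot\int_0^1\nabla\rho(x_0+\ell X\alpha+shZ)\,ds\tag{5}$$
are $O(M)$.

Finally, a convex function with Lipschitz gradient satisfies
$$|\nabla\rho(x)-\nabla\rho(x_0)|^2\le C\big(\rho(x)-\rho(x_0)-\nabla\rho(x_0)\cdot(x-x_0)\big).$$
The right side is $Ch\,(R(Y)-\nabla R(0)\cdot Y)\prec h$. ∎

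## 4. Proof of Theorem 5

The next proposition improves Cauchy's estimate by $\lambda^{-1/6}$ per derivative.

**Proposition 10.** There is $C_1$ such that, for fixed $\varepsilon'>0$ and $n\ge2$,
$$\partial_\kappa^na(x_0,\kappa)\prec k^{C_1}\gamma^{-n}\lambda^{-n/6}\qquad(1\le\gamma\le k^{1-\varepsilon'}).$$

By Lemmas 7 and 8 we may assume that $(x_0,\ell)$ is admissible. Note that $\lambda\ge k^{\varepsilon'}$. In this section $\nabla$ and $\operatorname{div}$ act on $\Gamma$, $W=\nabla\nu\ge0$ is the shape operator, $\alpha_T=\alpha-\mu\nu$, and $\omega=e^{i\pi/4}$. Put
$$\mathcal B_j=\{(y,t)\in\Gamma\times[0,\infty):\ |Y(y)|\le jM,\ t\le jM\lambda^{-1/2}\},\qquad j=1,2 .$$

### 4.1. Complex scaling

**Lemma 11.** The function $H(y,\zeta,\kappa)=e^{-i\kappa\alpha\cdot y}w(y+\zeta\nu(y))$ continues holomorphically to small $\zeta\neq0$ with $0\le\arg\zeta\le\pi/3$. On the ray $\zeta=\omega ht$ it is smooth up to $t=0$, with the same Taylor series in $\zeta$ as on the real ray. Each derivative in $(y,t,\kappa)$ is polynomially bounded on $\mathcal B_2$. After multiplication by $e^{-\varphi(y)}$, each derivative is negligible on $\mathcal B_2\setminus\mathcal B_1$.

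*Proof.* In (1), replace the distance to the source point $y'$ by $\sqrt Q$, where
$$Q=|y-y'|^2+2\zeta\,\nu(y)\cdot(y-y')+\zeta^2 .$$
By convexity $\nu(y)\cdot(y-y')\ge0$, so the three terms have arguments in $[0,2\pi/3]$. Hence $|Q|\approx|y-y'|^2+|\zeta|^2$, which gives the continuation. Also
$$(\operatorname{Re}\sqrt Q+\operatorname{Im}\sqrt Q)^2\ge\operatorname{Re}Q+\operatorname{Im}Q\ge|y-y'|^2 .$$
By the standard bounds on Hankel functions and Lemma 6, each derivative $H'$ of $H$ therefore satisfies, for some $N$,
$$|H'|\le C(k/|\zeta|)^N\max_{y'\in\Gamma}\exp\Big(-\tfrac k2\operatorname{Im}\sqrt Q-\gamma\big(|y-y'|-\alpha\cdot(y-y')\big)\Big).\tag{6}$$
This is a polynomial bound for $|\zeta|\ge1/k$.

For $|\zeta|\le1/k$, subtract from $H'$ its Taylor polynomial of degree $n-1$ along the real ray. The difference $g$ is $O(k^C|\zeta|^n)$ on that ray, by Lemma 6, and is $O(k^C|\zeta|^{-N})$ in the sector. Apply the Phragmén–Lindelöf principle to the subharmonic function
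$$\log|g|-\big(n-\tfrac3\pi(n+N)\arg\zeta\big)\log|\zeta| .$$
It gives $|g|\le k^{C'}|\zeta|^{(n-3N)/4}$ for $\arg\zeta=\pi/4$. Taking $n>3N$ proves the smoothness and the polynomial bounds.

If $|Y(y)|>M$, negligibility follows from Lemma 9(a). At the other points of $\mathcal B_2\setminus\mathcal B_1$ we have $M\sqrt{\ell/k}\le|\zeta|\le2M\ell$, and we use (6). Points $y'$ with $|Y(y')|>M$ contribute negligibly by (3) and Lemma 9(a). For the remaining $y'$ we have $|Q|^{1/2}\le CM\ell$, so
$$k\operatorname{Im}\sqrt Q\ge k|\zeta|^2/(2|Q|^{1/2})\ge cM.\qquad∎$$

Put $\zeta=\omega ht$, which is $o(1)$ on $\mathcal B_2$, and let $u=\det(I+\zeta W)^{1/2}H$. Write $\nabla^\kappa=\nabla+i\kappa\alpha_T$ and $\operatorname{div}^\kappa=\operatorname{div}+i\kappa\alpha_T\cdot{}$. The Helmholtz equation in normal coordinates, continued in $\zeta$, becomes
$$\mathcal Pu=0,\qquad u|_{t=0}=-1,\qquad\mathcal P=i\partial_t^2-h^2\big(\operatorname{div}^\kappa G\nabla^\kappa+\kappa^2+q_0\big).$$
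Here $G=(I+\zeta W)^{-2}$, and $q_0$ is a fixed smooth function of $(y,\zeta)$. Furthermore,
$$a=i\kappa\mu+\tfrac12\operatorname{tr}W+(\omega h)^{-1}\partial_tu|_{t=0}.\tag{7}$$

### 4.2. Structure and coercivity of $\mathcal P$

Let $e_1=\alpha,e_2,\dots,e_d$ be an orthonormal basis, with tangential parts $e_i^T$. Define
$$V_0=\ell\,\alpha_T\cdot\nabla,\qquad V_i=h\,e_i^T\cdot\nabla\quad(1\le i\le d).$$
We write $V^\beta$ for a word of length $|\beta|$ in these fields. Call a function $g$ on $\mathcal B_2$ *tame* if $V^\beta g\prec1$ for all $\beta$.

Fixed smooth functions of $(y,\zeta,\alpha)$ are tame, and so is $\lambda^{1/2}t$. The function $m=\mu/\theta=\partial_XR$ is tame by Lemma 9(b), because
$$V_0=(1-\mu^2)\partial_X-m\,\nu\cdot\nabla_Z,\qquad V_i=\theta(e_i^T\cdot\alpha)\partial_X+e_i^T\cdot\nabla_Z .$$
Since $\nabla\mu=W\alpha_T$, the function
$$\gamma^2h^3\,W\alpha_T\cdot\alpha_T=V_0m\tag{8}$$
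is tame as well.

Let $\mathcal D$ be the set of combinations, with tame coefficients, of
$$\lambda^2,\qquad\lambda V_l,\qquad V_iV_l\qquad(i\ge1,\ l\ge0).$$
Every bracket $[V_l,V_{l'}]$ is a tame combination of $V_1,\dots,V_d$. Hence $[V_l,\mathcal D]\subset\mathcal D$. We have
$$L_\Gamma=-h^2\Delta_\Gamma-i\kappa\sigma(2V_0+\ell\operatorname{div}\alpha_T)-(\kappa\sigma)^2m^2\in\mathcal D .$$
Now expand $G=I-2\zeta W+\zeta^2G_2$, with $G_2$ smooth. Using (8) and $\kappa h^2=\kappa\sigma\ell$, we obtain
$$\mathcal P-i\partial_t^2-L_\Gamma\in\lambda^{-1/2}\mathcal D.\tag{9}$$

For the rest of this section, norms and inner products are those of $L^2(\mathcal B_2,e^{-2\varphi}dS\,dt)$. Put $B=h^{3/2}W^{1/2}\nabla^\kappa$; the matrix $W^{1/2}$ will never be differentiated. Define
$$\|f\|_E^2=\|\partial_tf\|^2+\lambda\|f\|^2+\lambda^{-1}\|h\nabla f\|^2+\|t^{1/2}Bf\|^2,\qquad\|Vf\|_E=\max_l\|V_lf\|_E .$$
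Directly from the definitions,
$$\|Tg\|\prec\lambda^{3/2}\|g\|_E+\lambda^{1/2}\|Vg\|_E\qquad(T\in\mathcal D).\tag{10}$$
A *test function* is a smooth function supported in $\mathcal B_2$ that vanishes at $t=0$.

**Lemma 12.** Every test function satisfies $\|f\|_E^2\le C|\langle\mathcal Pf,f\rangle|$.

*Proof.* Since $G-I=-2\zeta W^{1/2}(I+o(1))W^{1/2}$, integration by parts gives
$$\langle\mathcal Pf,f\rangle=-i\|\partial_tf\|^2+\langle L_\Gamma f,f\rangle-2\omega\big\langle t(I+o(1))Bf,\ Bf+\xi f\big\rangle+O(\|f\|^2).$$
Here $\xi=2h^{3/2}W^{1/2}(\gamma\alpha_T-\nabla\varphi)$, and $\xi\prec1$ by (8).

Multiply by $|\kappa|/\kappa=1+o(1)$ and take minus the imaginary part. The first term gives $c\|\partial_tf\|^2$. The second is bounded below by (4). The third gives $c\|t^{1/2}Bf\|^2$, up to an error $\prec\|f\|^2$. The errors are absorbed by $\lambda\|f\|^2$. ∎

### 4.3. The commutator estimate

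**Lemma 13.** For smooth $g$, test functions $f$ and $0\le l\le d$,
$$\langle[\mathcal P,V_l]g,f\rangle\prec\big(\lambda^{5/6}\|g\|_E+\lambda^{-1/6}\|Vg\|_E\big)\|f\|_E .$$

*Proof.* Let $e$ be a constant vector. The covariant derivative of $e^T$ is $-(e\cdot\nu)W$. Hence $[\Delta_\Gamma,e^T\cdot\nabla]$ equals $-2\operatorname{div}(e\cdot\nu)W\nabla$ plus a smooth vector field. Conjugate this identity by $e^{i\kappa\alpha\cdot y}$, and use
$$e^T\cdot\nabla=e^T\cdot\nabla^\kappa-i\kappa\, e\cdot\alpha+i\kappa(e\cdot\nu)\mu,\qquad\nabla\big((e\cdot\nu)\mu\big)=\mu We^T+(e\cdot\nu)W\alpha_T .$$
The two terms containing $(e\cdot\nu)W\alpha_T\cdot\nabla^\kappa$ cancel, leaving
$$[\operatorname{div}^\kappa\nabla^\kappa,\ e^T\cdot\nabla]=-2\operatorname{div}(e\cdot\nu)W\nabla^\kappa+2i\kappa\mu\,We^T\cdot\nabla^\kappa+b_1\cdot\nabla+\kappa b_0,\tag{11}$$
with $b_0,b_1$ smooth and independent of $\kappa$.

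To obtain $-[L_\Gamma,V_l]$ for $l\ge1$, multiply (11) by $h^3$. For $l=0$, take $e=\alpha$ and multiply by $h^2\ell$, noting that $h^2\ell\mu=h^3m$. We estimate the resulting terms in turn.

- After integration by parts, the first term contributes $\prec\|Bg\|(\|h\nabla f\|+\|f\|)$.
- The second contributes $\prec\lambda\|Bg\|\|f\|$. For $l=0$ this follows from (8). For $l\ge1$ it follows from $\kappa h^{3/2}\mu=\kappa\sigma h^{1/2}m$.
- The last two terms lie in $\lambda^{-1}\mathcal D$.

Together with (9) and (10), this gives
$$\langle[\mathcal P,V_l]g,f\rangle\prec\big(\lambda^{1/2}\|Bg\|+\lambda^{1/2}\|g\|_E+\lambda^{-1/2}\|Vg\|_E\big)\|f\|_E .$$

For $T\ge2s>0$, comparing $F(t)$ with $F(t+s)$ on $[0,s]$ shows that
$$\int_0^T|F|^2\le Cs^2\int_0^T|F'|^2+Cs^{-1}\int_0^Tt|F|^2 .$$
Apply this with $F=Bg$ and $s=\lambda^{-2/3}$. By (8), $\|B\partial_tg\|\prec\lambda\|g\|_E+\|Vg\|_E$. Therefore
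$$\|Bg\|\prec\lambda^{1/3}\|g\|_E+\lambda^{-2/3}\|Vg\|_E.\qquad∎$$

### 4.4. Proof of Proposition 10

Put $u_n=(\kappa\partial_\kappa)^nu$, holding $h,\ell,\varphi$ fixed, and let $E_{n,j}=\max_{|\beta|=j}\|V^\beta u_n\|_E$. By Lemma 11, $E_{0,0}\le k^{C'}$ for a fixed $C'$. We claim that
$$E_{n,j}\prec A_{n,j}:=k^{C'}\lambda^{5(n+j)/6}.\tag{12}$$
We use induction on $n$ and, for fixed $n$, on $j$.

Write $\mathcal P=\mathcal P_0+\kappa\mathcal P_1+\kappa^2\mathcal P_2$. Differentiating $\kappa^{-2}\mathcal Pu=0$ shows that $\mathcal Pu_n$ is a linear combination of $\mathcal P_0u_i$ and $\kappa\mathcal P_1u_i$ with $i<n$. The operator $\mathcal P_0-i\partial_t^2$ is a tame combination of words of length at most 2. The operator $\lambda^{-1}\kappa\mathcal P_1$ is a tame combination of words of length at most 1.

Let $(n,j)\ne(0,0)$, $|\beta|=j$ and $E=E_{n,j}$. Then $V^\beta u_n$ vanishes at $t=0$. Let $\chi$ be a cutoff supported in $\mathcal B_2$ and equal to 1 on $\mathcal B_1$, and put $f=\chi^2V^\beta u_n$. By Lemmas 11 and 12, up to negligible errors,
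$$\|V^\beta u_n\|_E^2\le C|\langle\mathcal PV^\beta u_n,f\rangle|,\qquad\|f\|_E\le E .$$
The function $\mathcal PV^\beta u_n$ is a sum of terms of three kinds.

1. Single commutators $[\mathcal P,V_l]V^{\beta'}u_n$ with $|\beta'|=j-1$. By Lemma 13 they contribute $\prec(\lambda^{5/6}A_{n,j-1}+\lambda^{-1/6}E)E$.
2. Multiple commutators $TV^{\beta'}u_n$ with $T\in\mathcal D$ and $|\beta'|\le j-2$. By (10) they contribute $\prec(\lambda A_{n,j-2}+A_{n,j-1})E$.
3. Terms $V^\beta\mathcal P_0u_i$ and $V^\beta\kappa\mathcal P_1u_i$ with $i<n$. After one integration by parts in the $\partial_t^2$ term, they contribute $\prec(A_{i,j}+\lambda^{-1}A_{i,j+2}+A_{i,j+1})E$.

Hence $E^2\prec A_{n,j}E+\lambda^{-1/6}E^2+1$. Since $\lambda\ge k^{\varepsilon'}$, the term $\lambda^{-1/6}E^2$ can be absorbed. This proves (12).

The equation now also bounds $\partial_t^2V^\beta u_n$. Apply Sobolev's inequality on $(\Gamma\cap B(x_0,h))\times[0,\lambda^{-1/2}]$, where $\varphi=O(1)$. The number of derivatives needed depends only on $d$. Thus $h^{-1}\partial_tu_n(x_0,0)\prec k^{C_1}\lambda^{5n/6}$, with $C_1$ independent of $n$ and $\varepsilon'$. By (7), for $n\ge2$,
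$$\partial_\kappa^na\prec k^{C_1-n}\lambda^{5n/6}=k^{C_1}\gamma^{-n}\lambda^{-n/6}.\qquad∎$$

### 4.5. Extrapolation

By the integral formula for an $n$th finite difference, the left side in Theorem 5 is at most
$$C\int_0^{nk^{1-\varepsilon}}\gamma^{n-1}\,|\partial_\kappa^{n+j}a(x,k+i\gamma)|\,d\gamma .$$
By Proposition 10, the part $\gamma\ge1$ is $\prec k^{C_1-\varepsilon n/6}$.

For the part $\gamma\le1$, consider the square $|\operatorname{Re}\kappa-k|\le1$, $|\operatorname{Im}\kappa|\le1$. On it $\partial_\kappa^{n+j}a=O(k^{C_0+1})$, by Lemma 6 and Cauchy's estimate. On its top side the same function is $\prec k^{C_1-n/6}$. The top side has harmonic measure at least $1/4$ at each point of $k+i[0,1]$. The two-constants theorem gives the bound $Ck^{C_*-n/24}$ there, with $C_*$ independent of $n$ and $j$. Since $\varepsilon\le1/4$, Theorem 5 follows. ∎

## 5. The damped problem

In this section $k^{1-\varepsilon}/4\le\gamma\le Ck^{1-\varepsilon}$ with $\varepsilon\le1/4$, and $(x_0,\ell)$ is admissible. Thus $\lambda\approx k^\varepsilon$ and $h\le k^{-1/4}$. Call a quantity *mild* if it is $O(k^{C'\varepsilon})$ with $C'$ independent of $\varepsilon$. All norms are now taken in rescaled coordinates.

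### 5.1. Flattening and regularity

Choose $\mathbf e\in\{\pm e_1,\dots,\pm e_d\}$ with $\mathbf e\cdot\nu(x_0)\ge1/(2\sqrt d)$. Write $Y=(y,t)$, where $t$ is now the coordinate along $\mathbf e$. Let $\ell_{\mathbf e}\in\{\ell,h\}$ be its scale factor. By Lemma 9(b), $\ell_{\mathbf e}/h\prec1$, and
$$\partial_tR\ge c\quad\text{wherever }|Y|_\infty\le4M\text{ and }R\le1.\tag{13}$$
So for $|y|_\infty<4M$, the body $K$ meets $\{y\}\times[-4M,4M]$ in an initial segment ending at some $T(y)$. Put $T(y)=-4M$ if the intersection is empty.

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta(s)=s$ for $|s|\le3/2$ and $\vartheta(s)=\pm2$ for $\pm s\ge3$. Put $F=M\vartheta(T/M)$. By (13) and Lemma 9(b), $F$ is smooth and all its derivatives are $\prec1$. For $|t|<3M/2$, the exterior is $\{t>F(y)\}$. We flatten it by setting $s=t-F(y)$.

Let $D=(\theta\partial_X,\nabla_Z)$, so that $L_{\mathbb R^d}=-D\cdot D-2i(\lambda+i)\partial_X$. Let $b$ be the sesquilinear form of $\tilde L=e^{-\varphi}L_{\mathbb R^d}e^\varphi$. By (4), every compactly supported $f\in H^1(\mathbb R^d)$ satisfies
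$$|b(f,f)|\ge c\big(\lambda^{-1}\|Df\|^2+\lambda\|f\|^2\big).\tag{14}$$

**Lemma 14.** Let $f$ be smooth on $\overline\Omega$, supported in $|Y|_\infty<M$, and zero on $\Gamma$. Then $\|f\|_{H^n}\le(\text{mild})\|\tilde Lf\|_{H^n}$ for every $n$.

*Proof.* The fields $U_i=\partial_{y_i}+(\partial_iF)\partial_t$ are tangent to $\Gamma$. They commute with each other and with $\partial_t$. The bracket of $U_i$ with a coordinate derivative is $\partial_t$ times a function of $y$ with mild derivatives. Hence $[\tilde L,U^\beta]$ is a sum of terms $A_1gA_2U^{\beta'}$ with $|\beta'|<|\beta|$ and $g$ mild, where each $A_i$ is $1$, $\partial_t$ or a component of $D$.

Also $|\partial_tf|\le(\ell_{\mathbf e}/h)|Df|$. Apply (14) to $U^\beta f$ and integrate $A_1$ by parts. By induction this bounds $U^\beta f$ and $\partial_tU^\beta f$ for $|\beta|\le n$. In the coordinates $(y,s)$, the coefficient of $\partial_s^2$ in $\tilde L$ has modulus at least $(h/\ell_{\mathbf e})^2$. The equation therefore gives the remaining derivatives. ∎

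Fix a cutoff $\chi(Y)$ with bounded derivatives, supported in $|Y|_\infty<M$ and equal to 1 for $|Y|_\infty\le M/2$. Use (3) in (1) with $\varphi'=\varphi-|Y|/8$, which is at least $-1$ on $\Gamma$. With elliptic estimates at scale $1/k$, this gives $|\partial^\beta v|\le k^{C_\beta}e^{\varphi-|Y|/8}$ on $\operatorname{supp}\chi$. Hence
$$\tilde L(\chi e^{-\varphi}v)\ \text{ is negligible, with all its derivatives.}\tag{15}$$

Let $\psi\in C_c^\infty(-1,1)$ equal 1 near 0, and put
$$g=\chi e^{-\varphi}\psi(s),\qquad f=\chi e^{-\varphi}v+g .$$
By Lemma 9(a), $\varphi$ is bounded below on $\operatorname{supp}g$, so $g$ has mild derivatives. By (15) and Lemma 14, so does $f$. Since $v$ is constant on $\Gamma$,
$$\ell_{\mathbf e}\,\big(\mathbf e\cdot\nu(x_0)\big)\,a(x_0,\kappa)=e^{1/2}\,\partial_sf(0).\tag{16}$$

### 5.2. Proof of the first estimate in Theorem 1

We first show that, for $\kappa$ in the present range,
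$$|a(x_0,\kappa)-2i\kappa\min(\mu(x_0),0)|\le(\text{mild})\,k^{2/3}.\tag{17}$$
At a hidden point, $\mu\ge0$ by convexity, and Lemma 8 applies. At an admissible point put $m_0=\partial_XR(0)\prec1$ and $\delta_0=\ell^2/h=\sigma/\theta^3$. All derivatives of $R$ of order at least 2 are $O(\delta_0)$. Fix a small $c_0>0$.

Suppose $\delta_0\ge c_0$. Then $1/h=\theta/\sigma\le C\sigma^{-2/3}\le Ck^{2/3}$. By (16), $a$ is a mild multiple of $1/h$. So is $\kappa\mu=(\lambda+i)m_0/h$. This gives (17).

Suppose $\delta_0<c_0$. Then $2\le p(-1)\le-m_0+C\delta_0$, so $m_0\le-1$. Put $v_0=-\exp(-2i(\lambda+i)m_0R)$. In $\Omega$ we have $|v_0|\le e^{-2R}$, so $e^{-\varphi}|v_0|\le e^{1-|Y|/6}$ by Lemma 9(a). Since $|DR|=1$ in $\Omega$,
$$L_{\mathbb R^d}v_0=-\big(4(\lambda+i)^2m_0(\partial_XR-m_0)-2i(\lambda+i)m_0\,D\cdot DR\big)v_0 .$$
Thus Lemma 14 and (15) bound every derivative of $\chi e^{-\varphi}(v-v_0)$ by $(\text{mild})\,\delta_0$. Now $\partial_\nu v_0(x_0)=2i\kappa\mu(x_0)$ and $\delta_0/h=\theta^{-2}\le\sigma^{-2/3}$. This gives (17) again.

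Apply Cauchy's estimate to (17) on discs of radius $k^{1-\varepsilon}/2$ about the points $k+ilk^{1-\varepsilon}$. Then apply Theorem 5 with $n$ large; its formula is exact for linear functions of $\kappa$. Since $\varepsilon$ is arbitrary, the first estimate of Theorem 1 follows. In particular,
$$|k^{-1}a(x,k)-2i\min(\mu,0)|\le Ck^{-1/4}.\tag{18}$$

### 5.3. Discretization

In the coordinates $(y,s)$, the function $f$ is supported in the closure of $\mathcal Q=(-M,M)^{d-1}\times(0,3M)$ and vanishes on $\partial\mathcal Q$. Divide $\mathcal Q$ into $N^d$ equal boxes. Let $\mathcal S_N\subset H^1_0(\mathcal Q)$ be the tensor-product Lagrange finite element space of degree $q$. Let $z(x_0)$ be the vector of values of $F$ at the nodes of the base of $\mathcal Q$.

For an arbitrary real vector $z$, let $F_z$ be its piecewise polynomial interpolant. Let $b_z$ and $g_z$ be the form $b$ and the function $\chi e^{-\varphi}\psi(s)$, written on $\mathcal Q$ using $t=s+F_z(y)$. By (14) there is a unique $f_z\in\mathcal S_N$ with
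$$b_z(f_z,f')=b_z(g_z,f')\qquad\text{for all }f'\in\mathcal S_N .$$
Put $\mathcal N(z)=e^{1/2}\partial_sf_z(0)$. For given $\kappa,\ell,\mathbf e,N,q$, the function $\mathcal N$ does not depend on $x_0$.

**Proposition 15.** There is $C_2=C_2(d)\ge1$ with the following property. Given $\beta>0$ and $n$, there are $q$ and $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $k^\beta\le N\le k$:

(a) $\big|\ell_{\mathbf e}(\mathbf e\cdot\nu(x_0))\,a(x_0,\kappa)-\mathcal N(z(x_0))\big|\le CN^{-n}$.

(b) For $i\le n$ and $|z-z(x_0)|_\infty\le c$, the $i$th differential of $\mathcal N$ has norm at most $CN^{C_2(i+1)}$ with respect to $|\cdot|_\infty$.

(c) $\mathcal N(z(x_0))$ can be computed to within $CN^{-n}$ in $O(N^{3d})$ operations.

*Proof.* We choose $q$ first. We then choose $\varepsilon_0$ so small that each of the finitely many mild factors below is $O(N)$.

(a) Let $z=z(x_0)$, and let $f_I\in\mathcal S_N$ interpolate $f$. The differences $f-f_I$, $F-F_z$ and $g-g_z$ are at most $(\text{mild})N^{-q}$ in $W^{1,\infty}$. By (15) and an inverse inequality, for $f'\in\mathcal S_N$,
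$$|b_z(f_I-f_z,f')|=|b_z(f_I-g_z,f')|\le(\text{mild})N^{1-q}\|f'\| .$$
By (14), $\|f_I-f_z\|\le(\text{mild})N^{1-q}$. A second inverse inequality gives $|\partial_s(f-f_z)(0)|\le(\text{mild})N^{2+d/2-q}$. Take $q\ge n+d+3$ and use (16).

(b) In the nodal basis, (14) bounds the inverse of the stiffness matrix by $CN^d$, for every real $z$. For the $z$ in question we have $|F_z-F|\le1$, so $\varphi$ is bounded below on $\operatorname{supp}g_z$. Each matrix or load entry is the integral of a polynomial of degree at most 3 in $\nabla F_z$, whose coefficients are smooth functions of $F_z$. These entries and their $z$-derivatives of order at most $n$ are therefore $O(N^{C(d)})$. Differentiating the linear system gives (b).

(c) Compute each nodal value of $F$ by bisection, to a sufficiently high fixed power of $1/N$. This takes $O(\log k)$ steps per node. On each box, the integrands are polynomials of bounded degree times functions with mild derivatives. Gauss quadrature of sufficiently high fixed order therefore computes the entries to any prescribed power of $1/N$. By the bounds in (b), these errors change the output by $O(N^{-n})$. Gaussian elimination costs $O(N^{3d})$. ∎

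**Proof of Theorem 4.** If $k\ge\tau^{-4}$, return $2i\min(\mu(x),0)$. By (18) the error is $O(\tau)$.

Otherwise take $\beta=\delta/(12d)$ and $N=\lceil k^\beta\rceil$. Apply Proposition 15 with $n\ge1/(\beta\delta)$, and fix $\varepsilon\le\varepsilon_0$. In Theorem 5, take enough points to make the error $O(k^{-1/\delta})$.

At each of these finitely many complex wavenumbers, run Lemma 7. Use the value 0 if $x$ is found to be hidden, and use Proposition 15 otherwise. Combine the values as in Theorem 5. Since $\ell_{\mathbf e}\ge1/k$, the error in $a/k$ is $O(k^{-1/\delta})=O(\tau)$. The cost is $O(k^{\delta/4})=O(\tau^{-\delta})$. ∎

## 6. Polynomial approximation

We now indicate the base point by a subscript, as in $p_x,R_x,T_x$.

**Proposition 16.** Fix $A$ and $n$, and let $r^{-1/2}\le k\le r^{-A}$. Let $E\subset\Gamma$ have diameter $O(r)$. Suppose that for every fixed $\varepsilon$, every $\kappa$ as in §5, all $x,x'\in E$ and every $\ell$ with $(x,\ell)$ admissible,
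$$p_{x'}(X)-p_x(X)\prec r\qquad\text{whenever }|X|\le4M\text{ and }p_x(X)\le4dM.\tag{19}$$
Then on $E$, $a(\cdot,k)$ is within $Cr^n$ of a polynomial whose degree depends only on $A,n,d$. The polynomial may be taken in the ambient coordinates or in local graph coordinates on $\Gamma$.

*Proof.* Let $n'$ be large and $N=\lceil r^{-1/(4C_2)}\rceil$. Choose $q$ and $\varepsilon$ in Proposition 15 so that the error in (a) is $O(r^{n'})$ and (b) holds up to order $n'$. By Theorem 5 it suffices to approximate $a(\cdot,\kappa)$ for each of finitely many $\kappa=k+ilk^{1-\varepsilon}$.

If all points of $E$ are hidden, use the zero polynomial. Otherwise take $x_*\in E$ that is not hidden, and choose $\ell$ by Lemma 7. By (19), $(x,\ell)$ is admissible for every $x\in E$. Choose $\mathbf e$ with $\mathbf e\cdot\nu(x_*)\ge1/\sqrt d$. Then the same function $\mathcal N$ serves all of $E$.

*The data vary little on $E$.* Suppose $T_x(y)>T_{x'}(y)$. Then $R_x(y,T_x(y))\le0$. By (19) and (5), $R_{x'}-R_x\prec r$ at this point. On the other hand $R_{x'}(y,T_{x'}(y))\ge0$. So (13) gives $T_x(y)-T_{x'}(y)\prec r$. In particular $|z(x)-z(x_*)|_\infty\le Cr^{3/4}$.

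By Proposition 15(b), we may therefore replace $\mathcal N$ by its Taylor polynomial of degree $n'-1$ at $z(x_*)$, with error
$$CN^{C_2(n'+1)}r^{3n'/4}\le Cr^{n'/2-1/4}.$$

*Each component of $z(x)$ is within $Cr^{n'}$ of a polynomial of bounded degree.* Fix a node $y$. If $|T_{x_*}(y)|>7M/2$, the component is constant on $E$. Otherwise, by Lemma 9(b), in a ball of fixed size about the corresponding boundary point, $\Gamma$ is the graph over $\mathbf e^\perp$ of a function $\Psi$ with uniformly bounded derivatives. With $\pi$ the projection onto $\mathbf e^\perp$,
$$T_x(y)=\ell_{\mathbf e}^{-1}\big(\Psi(\pi x+\text{const})-\mathbf e\cdot x\big)\qquad(x\in E).$$
Since $\ell_{\mathbf e}^{-1}\le r^{-A}$, a Taylor polynomial of bounded degree approximates this to within $Cr^{n'}$. Since $T_x(y)$ varies by $O(r^{3/4})$ on $E$, Taylor expansion of $\vartheta$ gives the same conclusion for $M\vartheta(T_x(y)/M)$.

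Substitute these polynomials into the Taylor polynomial of $\mathcal N$. This adds an error $CN^{C_2n'}r^{n'}\le Cr^{3n'/4}$. Finally, multiply by $\ell_{\mathbf e}^{-1}$ and by a Taylor polynomial of $1/(\mathbf e\cdot\nabla\rho)$. For $n'$ large, Proposition 15(a) gives the result. ∎

**Proof of Theorem 2.** Take $L=4n+1$. Since $|a|\le Ck$, we may assume that $r$ is small. Fix an element $E$.

*Case $k\le r^{-1/2}$.* Extend $a$ constantly along the normals. By Lemma 6, its Taylor polynomial of degree $q$ has error $Ck^{C_0+1}(kr)^{q+1}$ on $E$. This is $O(r^n)$ for $q$ large.

*Case $k\ge r^{-4n}$.* By (18) it suffices to approximate $\min(\mu,0)$. Take $s\in\mathcal G\cap[r^n,2r^n]$. On $E$, the polynomial $P_s=s\mu+O(r^{2n})$ has constant sign. So $\min(\mu,0)$ is within $Cr^n$ either of 0 or of the smooth function $\mu$, throughout $E$.

*Case $r^{-1/2}\le k\le r^{-4n}$.* We verify (19). By the definition of the elements, for $x,x'\in E$ and $s\in\mathcal G$ with $|\rho(x+s\alpha)|\le1$,
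$$|\rho(x'+s\alpha)-\rho(x+s\alpha)|\le C\big(r|\rho(x+s\alpha)|+r^L\big).\tag{20}$$
Here $r^L/\ell\le r^L/h\le r$. In $[-5M,5M]$, the grid $\mathcal G/\ell$ has gaps of length at most $g_0=6Mr$.

Let $X$ be as in (19). By Lemma 9(b), $p_x$ and $p_x'$ are $\prec1$ on $[X-3g_0,X+3g_0]$. So (20) gives $p_{x'}(X')-p_x(X)\prec r$ at every grid point $X'$ of that interval. Choose grid points
$$X_0\in[X-g_0,X],\qquad X_1\in[X,X+g_0],\qquad X_2\in[X+2g_0,X+3g_0].$$
Convexity bounds $p_{x'}(X)$ above by interpolation from $X_0,X_1$, and below by extrapolation from $X_1,X_2$. This proves (19), and Proposition 16 applies. ∎

**Proof of the second estimate in Theorem 1.** Fix $\delta\in(0,1/2)$. Put $r=k^{-\delta}$, $r_1=k^{-1/3}r$ and $E=\Gamma\cap B(x_0,r_1)$.

On $\Gamma$, the function $x\mapsto hp_x(X)$ agrees with $\rho(x+\ell X\alpha)-\rho(x)$. The latter has bounded Hessian and gradient $O(\ell|X|)$. At a point $x$ as in (19), its gradient is also $\prec h^{1/2}$, by Lemma 9(b). Therefore
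$$p_{x'}(X)-p_x(X)\prec\min\big(r_1/\theta,\ r_1h^{-1/2}+r_1^2/h\big).$$
If $\theta\ge k^{-1/3}$, the first entry is at most $r$. Otherwise $h=\sigma/\theta\ge k^{-2/3}$, and the second is at most $2r$. So (19) holds.

Hence, for any $n$, there is a polynomial $P$ of bounded degree in graph coordinates with $|a-P|\le Ck^{-n}$ on $E$. Since $|a|\le Ck$, Markov's inequality gives $|\nabla^iP|\le Ckr_1^{-i}$ on a coordinate ball of radius $r_1/2$, for every $i$. With Lemma 6, the derivatives of $a-P$ of order $j+1$ are $O(k^{C_0+j+2})$ there. For $n$ large, interpolation gives $|\nabla^i(a-P)(x_0)|\le C$ for $i\le j$. Thus $|\nabla_\Gamma^ja(x_0)|\le Ck^{1+j/3+j\delta}$, and $\delta$ is arbitrary. ∎

**Proof of Corollary 3.** Place the origin inside $K$. By [16], $\eta$ solves the star-combined equation. Its operator on $L^2(\Gamma)$ has norm $O(k^{(d-1)/2})$ and is coercive with a constant independent of $k$.

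Apply Theorem 2 with $5n$ in place of $n$. Céa's lemma gives
$$\|\eta(k')-\eta_r(k')\|/k'\le Ck'r^{5n}\le Cr^n .$$
If $k>k'$, then (18) gives $|a(\cdot,k)/k-a(\cdot,k')/k'|\le Cr^n$.

It remains to note that $\|\eta\|_{L^2(\Gamma)}\ge ck$. For large $k$ this follows from (18). For bounded $k$ it follows by compactness, since $\eta\neq0$ by (1). ∎
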